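\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\rz}{{\mathbb R}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{note}{Note}

\title{The Lax--Phillips conjecture for two convex obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Dirichlet Laplacian outside two disjoint smooth convex
obstacles in any dimension. The curvature may vanish in an arbitrary way, and
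the shortest segment between the obstacles need not be unique. We show that the
lower limit of the imaginary parts of the scattering poles is the minimum, over
the shortest segments, of half the sum of the positive Lyapunov exponents. Thus
poles converge to the real axis, as Lax and Phillips conjectured, if and only
if both obstacles are flat at the ends of some shortest segment, and Ikawa's
modified conjecture holds for every convex pair. We also obtain lower bounds of
Weyl type for the number of poles, and a polynomial rate of convergence in the
flat case. No normal form is available in this generality. The poles are
produced by positivity of the quantized billiard operator on the imaginary
axis, which subharmonicity carries to the real axis.
\end{abstract}

\maketitle

\section{Known results on poles near the real axis.}

\subsection{Introduction}
Let $\cO\subset\rz^{n+1}$, $n\geq1$, be a compact set with $C^\infty$ boundary
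and connected complement, and let $-\Delta$ be the Dirichlet Laplacian outside
$\cO$. The resolvent $R(\lambda)=(-\Delta-\lambda^2)^{-1}$ is holomorphic for
$\Im\lambda<0$. As an operator $L^2_{\rm comp}\to L^2_{\rm loc}$ it has a
meromorphic continuation to $\Re\lambda>0$. We count poles only in this half
plane, so the parity of $n$ plays no role. The \emph{scattering poles}, or
\emph{resonances}, are denoted by $\lambda_j$ and repeated according to the
rank of the residue. With our sign convention $\Im\lambda_j>0$.

If $\cO$ is non-trapping, then each region $\Im\lambda\leq A\ln\Re\lambda$
contains only finitely many poles, by the theorem of Melrose and Sj\"ostrand
\cite{MS}; see \cite[\S4.6]{DZ}. For trapping obstacles Lax and Phillips
\cite[p.~158]{LP} conjectured that
\begin{equation}\tag{LP}
\text{there is a sequence of poles with }\Im\lambda_j\to0 .
\end{equation}
This is true when trapping is stable enough to give very accurate quasimodes
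\cite{TZ}. It is false in general, as we recall below, and Ikawa \cite{Ik90}
proposed the weaker statement
\begin{equation}\tag{MLP}
\text{some strip }0<\Im\lambda<a\text{ contains infinitely many poles.}
\end{equation}
Chaubet and Petkov \cite{CP} proved (MLP) for several strictly convex analytic
obstacles satisfying the non-eclipse condition.

\subsection{Two obstacles: strictly convex and degenerate cases}
Both conjectures were first tested on a pair of convex obstacles,
\begin{equation}\label{hyp}
\begin{gathered}
\cO=\Omega_1\cup\Omega_2,\qquad d=\operatorname{dist}(\Omega_1,\Omega_2)>0,\\
\Omega_1,\Omega_2\text{ compact and convex, with non-empty interior and }
C^\infty\text{ boundary.}
\end{gathered}
\end{equation}
Every segment of length $d$ joining the obstacles is a trapped ray.

If the curvatures are positive, there is one such segment, and its Poincar\'e
map has eigenvalues $\nu_j^{\pm1}$ with $\nu_1,\dots,\nu_n>1$. Bardos, Guillot
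and Ralston \cite{BGR} found infinitely many poles in every logarithmic
neighborhood of the real axis. Ikawa \cite{Ik83} and G\'erard \cite{Ge} showed
that the poles in a strip are asymptotic to the points
\begin{equation}\label{lattice}
\frac{\pi k}{d}+\frac{i}{4d}\sum_{j=1}^n(2\alpha_j+1)\ln\nu_j,
\qquad k\in\zz,\quad \alpha\in\zz_+^n .
\end{equation}
So (LP) fails and (MLP) holds. For analytic boundaries and non-resonant,
Diophantine $\ln\nu_j$, Iantchenko \cite{Ia} used the quantum Birkhoff normal
form to obtain complete expansions in logarithmic neighborhoods.

The first row of \eqref{lattice} approaches the real axis when the curvatures
tend to zero. This suggests that (LP) should hold when they vanish. Ikawa
\cite{Ik85} confirmed this for a class of pairs in $\rz^3$ having one shortest
segment, at whose ends all principal curvatures vanish to a prescribed finite
order. Farhy \cite{Fa} counted poles near the real axis in examples of this
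kind. Singularities of the wave trace also give poles for degenerate rays, but
only in logarithmic neighborhoods \cite{SZ}. On the other side, pole-free
strips are known for normally hyperbolic trapping \cite{Dy}, where the trapped
set has to be a smooth symplectic manifold. As far as we know, for a general
pair \eqref{hyp} it was not known when (LP) holds, or whether (MLP) does.

\section{Our results.}
We assume only \eqref{hyp}. Choose Euclidean coordinates $X=(x,x_{n+1})$ in
which $\Omega_1\subset\{x_{n+1}\leq0\}$ and $\Omega_2\subset\{x_{n+1}\geq d\}$.
The parts of the boundaries that face each other are graphs
\[
x_{n+1}=-f_1(x),\qquad x_{n+1}=d+f_2(x),\qquad f_1,f_2\geq0\text{ convex}.
\]
On the common domain of $f_1$ and $f_2$ put
\[
g=f_1+f_2,\qquad Z=\{g=0\},\qquad V(t)=\vol\{g\leq t\}.
\]
The set $Z$ is compact, convex and non-empty, and $f_1,f_2$ are smooth near it.
The shortest segments are $\{z\}\times[0,d]$, $z\in Z$. For $z\in Z$ let
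$B_j=I+d\,f_j''(z)$. The eigenvalues of $B_1B_2$ are at least $1$, and we write
them as $\cosh^2t_j(z)$, $t_j(z)\geq0$. The Poincar\'e map of the segment has
eigenvalues $\nu_j^{\pm1}$ with $\nu_j=e^{2t_j(z)}$ (Lemma \ref{l-quad}). We
define
\begin{equation}\label{gamma}
\gamma(z)=\frac1{4d}\sum_{j=1}^n\ln\nu_j=\frac1{2d}\sum_{j=1}^nt_j(z),
\qquad \gamma=\min_{z\in Z}\gamma(z).
\end{equation}
Note that $\gamma(z)=0$ exactly when $f_1''(z)=f_2''(z)=0$.

\begin{theorem}\label{th-main}
Assume \eqref{hyp} and let $\eps>0$.
\begin{enumerate}
\item There is $C$ such that the region $\Re\lambda\geq C$,
$-1\leq\Im\lambda\leq\gamma-\eps$ contains no poles. In this region
$\|\psi R(\lambda)\psi\|\leq C_\psi|\lambda|^C$ for every
$\psi\in C_0^\infty(\rz^{n+1})$.
\item As $r\to\infty$,
\[
\#\{\lambda_j:\ 1\leq\Re\lambda_j\leq r,\ |\Im\lambda_j-\gamma|\leq\eps\}
\ \geq\ r^{1+\frac n2-o(1)}\,V(1/r).
\]
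\end{enumerate}
\end{theorem}

The right hand side in (2) is always at least $r^{1-o(1)}$, since
$V(t)\geq ct^{n/2}$. This settles both conjectures for two convex obstacles.

\begin{corollary}
Under \eqref{hyp} we have $\liminf_{\Re\lambda_j\to\infty}\Im\lambda_j=\gamma$.
Hence {\rm(MLP)} always holds, and {\rm(LP)} holds if and only if there is a
shortest segment at both ends of which the second fundamental form vanishes.
\end{corollary}

When $\gamma=0$ the convergence is polynomial. If $g''(z)=0$, then $g\geq0$
forces the cubic terms at $z$ to vanish. So the next theorem applies with $p=4$
whenever $\gamma=0$, and gives poles with
$\Im\lambda_j\leq|\lambda_j|^{-1/3+o(1)}$.

\begin{theorem}\label{th-flat}
Assume \eqref{hyp}, and suppose that $g(x)=O(|x-z|^p)$ for some $z\in Z$ and
$p\geq4$. If $0<\alpha<\frac{p-2}{p+2}$, then as $r\to\infty$
\[
\#\{\lambda_j:\ 1\leq\Re\lambda_j\leq r,\ \Im\lambda_j\leq(\Re\lambda_j)^{-\alpha}\}
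\ \geq\ r^{1+\frac n2(1-\alpha)-\frac np(1+\alpha)-o(1)} .
\]
\end{theorem}

\begin{note}
(1) Suppose that $g''(z)$ has a kernel of dimension $q$ for some $z\in Z$.
By convexity $g(z+x'+x'')\leq C(|x'|^4+|x''|^2)$, where $x'$ lies in the kernel
and $x''$ is orthogonal to it. Theorem \ref{th-main} then gives at least
$r^{1+q/4-o(1)}$ poles in a strip. Thus the linear count of \eqref{lattice}
fails as soon as one $\nu_j$ equals $1$.

(2) For two parallel cylinders of radius $a$ in $\rz^3$, facing each other and
closed by convex caps, $\gamma=(2d)^{-1}\operatorname{arccosh}(1+d/a)$ and the
bound is $r^{3/2-o(1)}$. For two parallel flat faces $\gamma=0$, the bound is
$r^{1+n/2-o(1)}$, and Theorem \ref{th-flat} holds for all $\alpha<1$.

(3) Both bounds are of Weyl type. Up to $r^{o(1)}$ they equal $r^{1+n}$ times
the volume of $\{(x,\xi):|\xi|^2+g(x)\leq r^{-1-\alpha}\}$, with $\alpha=0$ in
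Theorem \ref{th-main} and $g=|x|^p$ in Theorem \ref{th-flat}. We do not prove
matching upper bounds.
\end{note}

The expansions \eqref{lattice} come from a model operator attached to the
trapped ray. For a general convex $g$ there is no such model: the degeneracy may
have different, or infinite, orders in different directions, and may vary along
$Z$. We therefore do not construct the poles. We use G\'erard's quantized
billiard operator $M(\lambda)$, for which the poles are the zeros of
$\det(I-M(\lambda))$, and study the functions
\begin{equation}\label{Fk}
F_k(\lambda)=e^{2idk\lambda}\tr M(\lambda)^k .
\end{equation}
On the negative imaginary axis $F_k$ is the trace of a positive operator, and
test functions bound it from below. It grows at most polynomially in the lower
half plane, so by subharmonicity it is also large, on average, near the real
axis. There, convexity makes $F_k$ a slowly varying function, even for $k$
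almost as large as $|\lambda|$. This allows us to extract $F_k$ from the
determinant and to bound it by a sum over poles.

Several ingredients have precedents. Positivity at imaginary frequency was used
to count poles by Lax and Phillips \cite{LP69}, and together with subharmonicity
by Christiansen \cite{Ch}. The passage from a complex point to a real average is
in the spirit of Herman \cite{He}. On the imaginary axis our determinant is the
one that appears in the Casimir effect \cite{KK}; Fang and Strohmaier \cite{FS}
related its decay there to the shortest ray, for obstacles that are strictly
convex near that ray. Proposition \ref{p-trace} is a variant of Sj\"ostrand's
local trace formula \cite{Sj}. The logarithmic weights are used as in
\cite{NSZ}, and the pole-free strip is obtained by the WKB iteration of
\cite{Ik88,NZ}, carried out here without hyperbolicity.

The paper is organized as follows. Section \ref{s-G} contains the geometry and
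the escape function. In Section \ref{s-M} we bound the billiard operator in
logarithmic neighborhoods, and in Section \ref{s-gap} we prove the first part of
Theorem \ref{th-main}. Section \ref{s-imag} treats the imaginary axis. The
existence of poles is proved in Section \ref{s-poles}. The standard facts about
the billiard operator that we need are justified in Appendix \ref{s-app}.

\section{The billiard relation and the escape function.}\label{s-G}

\subsection{The escape function}
Let $\bn(X)$ be the unit normal pointing out of $\cO$, and let
${\mathcal B}=\{(X,\xi)\in T^*\partial\cO:|\xi|\leq1\}$. To
$\rho=(X,\xi)\in{\mathcal B}$ we attach the outgoing direction
\[
\Xi(\rho)=\xi+\sqrt{1-|\xi|^2}\,\bn(X).
\]
The \emph{billiard relation} $\cR\subset{\mathcal B}\times{\mathcal B}$ consists
of the pairs $(\rho',\rho)$ such that $X$ and $X'$ lie on different obstacles,
$X'=X+\ell\,\Xi(\rho)$ for some $\ell>0$, and $\xi'$ is the tangential part of
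$\Xi(\rho)$ at $X'$. Tangent rays are allowed, and $X'$ may be either the point
where the half line enters the obstacle or the point where it leaves it. The set
$\cR$ is compact, and $\ell\geq d$ on it.

Let $K$ be the set of points $(X,0)$ where $X$ is an end of a shortest segment.
If $\ell=d$, then $\rho,\rho'\in K$. By compactness, for every open neighborhood
$W$ of $K$ there is $c_W>0$ such that
\begin{equation}\label{cW}
\ell-d\geq c_W\quad\text{on }\cR\setminus(W\times W).
\end{equation}

\begin{lemma}\label{l-G}
There is a real $G\in C_0^\infty(T^*\partial\cO)$, vanishing on $K$, such that
\[
G(\rho')-G(\rho)\geq\ell-d\quad\text{on }\cR .
\]
\end{lemma}

\begin{proof}
Let $a_1,a_2$ be the ends of a shortest segment. For $X\in\partial\Omega_j$ we
take the Morawetz multiplier $G_0(\rho)=(X-a_j)\cdot\Xi(\rho)$. It is continuous
on ${\mathcal B}$, smooth near $K$, and zero on $K$. Let $(\rho',\rho)\in\cR$
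with, say, $X\in\partial\Omega_1$. Then $\Xi(\rho')=\Xi(\rho)+c\,\bn(X')$ with
$c\geq0$, and $(X'-a_2)\cdot\bn(X')\geq0$ by convexity. Hence
\[
G_0(\rho')\geq(X'-a_2)\cdot\Xi(\rho)=G_0(\rho)+\ell-(a_2-a_1)\cdot\Xi(\rho)
\geq G_0(\rho)+\ell-d .
\]
Choose $G\in C_0^\infty$ equal to $2G_0$ on a small neighborhood $W$ of $K$,
with $|G-2G_0|\leq c_W/2$ on ${\mathcal B}$, and use \eqref{cW}.
\end{proof}

\subsection{The length function near the shortest segments}
Fix a compact convex neighborhood $U$ of $Z$. We take it so thin that $f_1,f_2$
are smooth near $U$ and that every segment joining the two graphs over $U$ is
transversal to both. The length of the segment from the point
$X\in\partial\Omega_1$ over $x$ to the point $X'\in\partial\Omega_2$ over $y$ is
\[
\ell(x,y)=\bigl(|x-y|^2+(d+f_1(x)+f_2(y))^2\bigr)^{1/2}.
\]
This segment gives the point of $\cR$ with $\rho=(x,-\ell_x)$ and
$\rho'=(y,\ell_y)$. If $x$ and $y$ move linearly, then $f_j''\geq0$ gives
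\begin{equation}\label{second}
\ddot\ell\geq\ell^{-1}\,|\Pi(\dot X'-\dot X)|^2,
\end{equation}
where $\Pi$ is the projection orthogonal to the segment. So $\ell$ is convex on
$U\times U$, and $\ell_{xx},\ell_{yy}\geq cI$ there. We also have
\begin{equation}\label{excess}
c\bigl(|x-y|^2+f_1(x)+f_2(y)\bigr)\leq\ell-d\leq\frac{|x-y|^2}{2d}+f_1(x)+f_2(y).
\end{equation}
Since $f_j\geq0$, we have $|\nabla f_j|^2\leq Cf_j$. Thus $|\nabla f_1(x)|^2$,
$|\nabla f_2(y)|^2$, $|\ell_x|^2$ and $|\ell_y|^2$ are all $O(\ell-d)$, and
\begin{equation}\label{mixed}
\ell_{xy}=\ell^{-1}\bigl(-I+\nabla f_1\otimes\nabla f_2-\ell_x\otimes\ell_y\bigr)
=-d^{-1}I+O(\ell-d).
\end{equation}
The quadratic part of $\ell$ at $(z,z)$, $z\in Z$, is $q_z/d$, where
\[
q_z(x,y)=\tfrac12B_1x\cdot x+\tfrac12B_2y\cdot y-x\cdot y .
\]

\begin{lemma}\label{l-quad}
Let $z\in Z$. The Poincar\'e map has eigenvalues $e^{\pm2t_j(z)}$. Moreover:
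\begin{enumerate}
\item The Hessian of the sum of $2b$ terms
\[
q_z(x_0,x_1)+q_z(x_2,x_1)+q_z(x_2,x_3)+\dots+q_z(x_{2b},x_{2b-1})
\]
with respect to $x_0,\dots,x_{2b-1}$ has determinant at least
$2^{-n}e^{4bd\gamma(z)}$. The same holds with the obstacles exchanged.
\item The operator on $L^2(\rz^n)$ with kernel $(2\pi d)^{-n/2}e^{-q_z(x,y)/d}$
has norm $e^{-d\gamma(z)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The singular values of $B_1^{-1/2}B_2^{-1/2}$ are $1/\cosh t_j$, and
$\det B_1\det B_2=\prod\cosh^2t_j$. Hence there are linear maps $L_1,L_2$ with
$|\det L_1\det L_2|=1$ such that
\[
q_z(L_1x,L_2y)=\sum_{j=1}^n\bigl(\tfrac12\cosh t_j\,(x_j^2+y_j^2)-x_jy_j\bigr).
\]
This substitution changes neither the determinant in (1) nor the norm in (2), so
we may take $n=1$. The linearized rays solve $x_{i+1}+x_{i-1}=2x_i\cosh t$, which
gives the eigenvalues. The Hessian in (1) is tridiagonal, with diagonal
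$(\cosh t,2\cosh t,\dots,2\cosh t)$ and off-diagonal entries $-1$. Its
determinant is $\cosh(2bt)\geq e^{2bt}/2$. For (2) we scale to $d=1$. If $t>0$,
the positive function $e^{-x^2\sinh t/2}$ is an eigenfunction with eigenvalue
$e^{-t/2}$, which is therefore the norm. If $t=0$, we have a heat operator, of
norm $1$.
\end{proof}

\section{The quantum billiard operator in logarithmic neighborhoods.}\label{s-M}

Let $H_j(\lambda)v$ be the outgoing solution of $(\Delta+\lambda^2)u=0$ outside
$\Omega_j$ alone, with boundary value $v$. On
$L^2(\partial\cO)=L^2(\partial\Omega_1)\oplus L^2(\partial\Omega_2)$ we define
\[
\cM(\lambda)(v_1,v_2)=\bigl(H_2v_2|_{\partial\Omega_1},\,H_1v_1|_{\partial\Omega_2}\bigr).
\]
The quantum billiard operator $M$ of \cite{Ge,Ia} is the block of $\cM^2$ on
$\partial\Omega_1$. Odd powers of $\cM$ have trace zero, and
\[
\tr\cM^{2k}=2\tr M^k,\qquad D(\lambda):=\det(I+\cM(\lambda))=\det(I-M(\lambda)).
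\]
Throughout, $\sigma=\Im\lambda$, $h=1/\Re\lambda$ and
\[
\Lambda_A=\{\lambda:\ \Re\lambda\geq C_A,\ |\Im\lambda|\leq A\ln\Re\lambda\},
\]
with $C_A$ large. We use the semiclassical calculus of \cite{Zw}, with the sign
chosen so that $e^{-i\varphi/h}$ is microlocalized on the graph of $d\varphi$.
Except in Section \ref{s-imag}, $\partial\cO$ carries a smooth density equal to
$dx$ on the two graphs over $U$. The trace norm is $\|\cdot\|_1$.

\begin{proposition}\label{p-facts}
Let $A>0$.
\begin{enumerate}
\item[(a)] $\cM(\lambda)$ is a holomorphic family of trace class operators in
$\Lambda_A$ and in $\Im\lambda<0$. There is $N_0$, independent of $A$, such that
\[
\|\cM\|_1\leq Ch^{-N_0}e^{N_0|\sigma|}\ \text{ in }\Lambda_A,\qquad
\|\cM\|_1\leq C|\lambda|^{N_0}e^{d\sigma}\ \text{ for }\sigma\leq-1 .
\]
\item[(b)] The poles in $\Lambda_A$ are the zeros of $D$, with multiplicities.
In a strip, a polynomial bound for $(I+\cM)^{-1}$ gives one for $\psi R\psi$.
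\item[(c)] In $\Lambda_A$ the operator $\cM$ is microlocalized on $\cR$. That
is, $\|Q_1\cM Q_2\|_1=O(h^\infty)$ for pseudodifferential operators $Q_1,Q_2$ of
order $0$ such that ${\rm WF}_h(Q_1)\times{\rm WF}_h(Q_2)$ does not meet $\cR$.
\item[(d)] Let $Q=\Op_h(\chi)$, where $0\leq\chi\leq1$ and $\chi$ is supported
close to $K$. In $\Lambda_A$, modulo $O(h^\infty)$, each of the two non-zero
blocks of $Q\cM Q$ has a kernel
\[
(2\pi h)^{-n/2}e^{-i\lambda\ell(x,y)}a,\qquad a\sim\sum_{l\geq0}h^la_l(x,y;\sigma).
\]
The $a_l$ are smooth, polynomial in $\sigma$ of degree at most $2l$, and
supported where $\rho,\rho'\in\supp\chi$. Moreover
$|a_0|\leq d^{-n/2}(1+C(\ell-d))$.
\end{enumerate}
\end{proposition}

The proof is in Appendix \ref{s-app}. From now on $\chi=1$ on an open
neighborhood $W$ of $K$, and $M_0=Q\cM Q$. The point of the next bound is that
it does not depend on $A$.

\begin{proposition}\label{p-log}
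Let $A,\eps>0$. For $\lambda\in\Lambda_A$ with $h$ small enough,
$e^{id\lambda}\cM(\lambda)$ is conjugate to an operator of norm at most
$1+h^{1-\eps}$ and of trace norm at most $h^{-n-1}$. In particular, for all
$k\geq1$,
\begin{equation}\label{Fbound}
|F_k(\lambda)|\leq h^{-n-1}\exp(2kh^{1-\eps}),\qquad
\ln|D(\lambda)|\leq h^{-n-1}e^{d\sigma}.
\end{equation}
\end{proposition}

\begin{proof}
Let $s=L\ln(1/h)$, where $L>A$ will be chosen large, and put
$Y=\Op_h(e^{sG})$. The symbols $e^{\pm sG}$ are polynomially bounded in $1/h$,
and each derivative multiplies them by $O(s)$. So the usual expansions hold with
remainders $O(h^\infty)$, each term gaining a factor $hs^2$ on the preceding
one. In particular $Y$ is invertible, and $Y^{-1}$ has the symbol
$e^{-sG}(1+O(hs^2))$.

We first treat $\cM-M_0$. It is microlocalized on $\cR\setminus(W\times W)$,
where $G(\rho')-G(\rho)\geq c_W$. Insert on both sides a finite microlocal
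partition of unity such that $G$ oscillates by less than $c_W/4$ on each piece.
This gives
\[
\|Y^{-1}e^{id\lambda}(\cM-M_0)Y\|_1\leq
Ch^{-N_0}e^{(N_0+d)|\sigma|}e^{-sc_W/2}+O(h^\infty),
\]
which is $O(h)$ if $L$ is large.

By stationary phase, the blocks of $Y^{-1}e^{id\lambda}M_0Y$ have kernels
\[
(2\pi h)^{-n/2}e^{-i(\ell-d)/h}\,\tilde a,\qquad
\tilde a=e^{\sigma(\ell-d)-s(G(\rho')-G(\rho))}\bigl(a_0+O(hs^2)\bigr).
\]
By Lemma \ref{l-G} the exponential in $\tilde a$ is at most
$e^{-(s-\sigma)(\ell-d)}$, and $s-\sigma\to\infty$. Hence $\tilde a$ is bounded,
and each derivative costs a factor $O(s)$. By Proposition \ref{p-facts}(d) and
\eqref{mixed},
\[
\frac{|\tilde a|^2}{|\det\ell_{xy}|}\leq
e^{-2(s-\sigma)(\ell-d)}\bigl(1+C(\ell-d)\bigr)+O(hs^2)\leq1+O(hs^2).
\]
If $T$ is one of these blocks, then $T^*T$ is a pseudodifferential operator
whose symbol is the left hand side, up to $O(h^{1-\eps/2})$. The sharp
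G\aa rding inequality gives $\|T\|\leq1+O(h^{1-\eps/2})$. As $T$ is
microlocalized in a fixed compact set, $\|T\|_1=O(h^{-n})$.
\end{proof}

\section{The pole-free strip.}\label{s-gap}

In this section $|\sigma|\leq A$, $\eps>0$ is fixed, and
$\theta=e^{d(\sigma-\gamma+\eps)}$.

\subsection{Iteration near the trapped set}
\begin{lemma}\label{l-wkb}
If $\supp\chi$ is close enough to $K$, then for every $C_1$ and all small $h$,
\[
\|M_0^m\|\leq h^{-n}\theta^m,\qquad 1\leq m\leq C_1\ln(1/h).
\]
\end{lemma}

\begin{proof}
The amplitudes $a_l$ are supported in a compact set $\Sigma$ in the interior of
$U\times U$. On $\Sigma$ we have $\ell\leq d+\delta$, and $\delta\to0$ as
$\supp\chi$ shrinks to $K$. We call a family of functions depending on $m$
\emph{tame} if each of its derivatives is bounded by $Cm^C$, with $C$ depending
on the order of the derivative.

\emph{Step 1: rays.} Consider chains $x_0,\dots,x_m\in U$, viewed as points
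lying alternately on the two obstacles. Let $\ell_i(x_{i-1},x_i)$ be the length
of the $i$th segment, and let $\varphi_m(x_0,x_m)$ be the minimum of
$\sum\ell_i$ over $x_1,\dots,x_{m-1}\in U$. This is a convex function on
$U\times U$. A \emph{ray} is a chain in the interior of $U$ at which $\sum\ell_i$
is critical with respect to $x_1,\dots,x_{m-1}$.

Vary a ray, keeping its ends fixed. Let $\Pi_i$ be the projection orthogonal to
the $i$th segment. By the law of reflection,
$w_i:=|\Pi_i\dot X_i|=|\Pi_{i+1}\dot X_i|$ for $0<i<m$, and by transversality
$w_i\geq c|\dot x_i|$. With $w_0=w_m=0$, \eqref{second} gives
\[
\sum\ddot\ell_i\geq c\sum(w_i-w_{i-1})^2\geq c\,m^{-2}\sum|\dot x_i|^2 .
\]
So a ray is the unique minimizing chain with its ends, and the inverse of the
Hessian is $O(m^2)$. By the implicit function theorem, the set ${\mathcal U}_m$
of pairs $(x_0,x_m)$ joined by a ray is open, and all the $x_i$, as well as
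$\varphi_m$, are tame functions on it. Let ${\mathcal K}_m\subset{\mathcal U}_m$
be the compact set of ends of rays all of whose segments belong to $\Sigma$.
Since the $x_i$ are tame, ${\mathcal U}_m$ contains the neighborhood of
${\mathcal K}_m$ of some radius $(Cm^C)^{-1}$.

\emph{Step 2: determinants.} Along a ray put
\[
\Phi_i(y)=\varphi_i(x_0,y)+\ell_{i+1}(y,x_{i+1}),\qquad J_i=\det\Phi_i''(x_i).
\]
Then $\Phi_i''\geq cI$. We claim that, for $\delta$ small and for rays with
segments in $\Sigma$,
\begin{equation}\label{J}
\prod_{i=j}^{m-1}\Bigl(J_i^{-1/2}\max|e^{\sigma\ell}a_0|\Bigr)\leq C\theta^{m-j},
\qquad 1\leq j\leq m .
\end{equation}
Fix an integer $b$. By successive elimination of variables,
$J_j\cdots J_{j+2b-1}$ is the determinant of the Hessian of
\[
\varphi_j(x_0,x_j)+\ell_{j+1}+\dots+\ell_{j+2b}
\]
with respect to $x_j,\dots,x_{j+2b-1}$. Dropping the convex term $\varphi_j$ can
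only decrease it. By \eqref{excess}, the points $x_j,\dots,x_{j+2b}$ are within
$o(1)$ of a single $z\in Z$ as $\delta\to0$. Lemma \ref{l-quad}(1) therefore
gives $J_j\cdots J_{j+2b-1}\geq2^{-n-1}d^{-2bn}e^{4bd\gamma}$ for small
$\delta$. Also $|e^{\sigma\ell}a_0|\leq d^{-n/2}e^{d\sigma}(1+C\delta)$. We
obtain \eqref{J} by taking first $b$ large and then $\delta$ small.

\emph{Step 3: stationary phase.} We show that for every $L$ the blocks of
$M_0^m$ have kernels
\begin{equation}\label{ansatz}
(2\pi h)^{-n/2}e^{-i\varphi_m/h}\sum_{l<L}h^lu_{m,l}(x_0,x_m)
+O_{L^2}(h^{L-C_2}),
\end{equation}
where $C_2$ does not depend on $L$, $\supp u_{m,l}\subset{\mathcal K}_m$, and
\begin{equation}\label{amp}
\|u_{m,l}(x_0,\cdot)\|_{C^s}\leq Cm^C\theta^m,\qquad C=C(l,s).
\end{equation}
For $m=1$ we take $u_{1,l}=e^{\sigma\ell}a_l$. To pass from $m$ to $m+1$ we
integrate in $y=x_m$, with the phase $\Phi_m$. This phase is uniformly convex on
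$U$. If $y_*$ is its minimum point in $U$, then
$|\nabla\Phi_m(y)|\geq c|y-y_*|$ on the support of the amplitude. Tame functions
have derivatives bounded by powers of $\ln(1/h)$. So the region
$|y-y_*|>h^{2/5}$ contributes $O(h^\infty)$, by integration by parts. If the
remaining region meets the support, then by Step 1 the phase is smooth there and
$y_*$ is an interior critical point. It extends the ray by one segment, and
$\Phi_m(y_*)=\varphi_{m+1}(x_0,x_{m+1})$. Stationary phase gives the recursion
\begin{gather*}
u_{m+1,l}=T_mu_{m,l}+\sum_{l'=1}^lP_{m,l'}u_{m,l-l'},\\
(T_mu)(x_0,x_{m+1})=e^{-i\pi n/4}J_m^{-1/2}\,
(e^{\sigma\ell}a_0)(x_m,x_{m+1})\,u(x_0,x_m).
\end{gather*}
Here $P_{m,l'}$ is a differential operator of order at most $2l'$ with tame
coefficients, followed by evaluation at $x_m=y_*$. The new amplitudes are
supported in ${\mathcal K}_{m+1}$.

The product $T_{m-1}\cdots T_j$ is composition with the tame map
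$x_m\mapsto x_j$, times a product of $m-j$ weights. The functions $\ln J_i$ are
tame, and $s$ derivatives fall on at most $s$ of the factors
$e^{\sigma\ell}a_0$. So \eqref{J} bounds this product of operators on $C^s$ by
$Cm^C\theta^{m-j}$. Summing the recursion gives \eqref{amp}, by induction on
$l$. Since $\theta^m\leq h^{-C}$, the remainder produced at each step is
$O(h^{L-C})$ with $C$ independent of $L$. The later steps multiply its $L^2$
norm by at most $\|M_0\|^m\leq h^{-C}$. This proves \eqref{ansatz}. For large
$L$, the Hilbert--Schmidt norm of \eqref{ansatz} gives the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}(1)}
Fix $\chi$ as in Lemma \ref{l-wkb}. Write $I-Q^2=Q_++Q_-$, where the
pseudodifferential operator $Q_\pm$ is microsupported in
$\{\pm G\geq-c_W/2\}\setminus W$. Consider a sequence of points, each related to
the next by $\cR$, that starts in ${\rm WF}_h(Q_+)$. By Lemma \ref{l-G} and
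\eqref{cW}, all its later points lie in $\{G\geq c_W/2\}$. This set does not
meet $K$, so $G$ increases by a fixed amount at every step, and the sequence has
bounded length. The same is true of sequences that end in ${\rm WF}_h(Q_-)$. Put
${\mathcal N}=Q^2\cM$. By Proposition \ref{p-facts}(c) there is an integer $P$
such that
\begin{equation}\label{nil}
\cM^PQ_+=O(h^\infty),\qquad Q_-\cM{\mathcal N}^j\cM^{P-j}=O(h^\infty),
\quad0\leq j\leq P .
\end{equation}

Let $m=k+2P\leq C_1\ln(1/h)$ with $k\geq1$. We have
\[
\cM^m-\cM^P{\mathcal N}^k\cM^P
=\sum_{j=0}^{k-1}\cM^{P+k-1-j}(Q_++Q_-)\cM{\mathcal N}^j\cM^P .
\]
Every term on the right contains one of the products \eqref{nil}. The powers
${\mathcal N}^j=QM_0^{j-1}Q\cM$ are polynomially bounded in $1/h$, by Lemma
\ref{l-wkb}. So the right hand side is $O(h^\infty)\max_{i\leq m}\|\cM^i\|$. It
follows first that this maximum is polynomially bounded, and then that
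\[
\|\cM^m\|\leq h^{-N_1}\theta^m,\qquad m\leq C_1\ln(1/h),
\]
for small $h$, where $N_1$ does not depend on $C_1$.

If $\sigma\leq\gamma-2\eps$, then $\theta\leq e^{-d\eps}$. Choose
$C_1>N_1/(d\eps)$. Then $\|\cM^m\|\leq1/2$ for $m=\lfloor C_1\ln(1/h)\rfloor$,
and the Neumann series gives $\|(I+\cM)^{-1}\|=O(h^{-N_1})$. We conclude by
Proposition \ref{p-facts}(b).\qed

\section{The quantum billiard operator on the imaginary axis.}\label{s-imag}

Let $\lambda=-i\mu$ with $\mu$ large, and put $\mu'=\mu+n/(2d)$. Let $T_\mu$ be
the operator on $L^2(U)$ with kernel
\[
T_\mu(y,x)=\Bigl(\frac{\mu'}{2\pi d}\Bigr)^{n/2}
\exp\Bigl(-\mu'\Bigl(f_1(x)+\frac{|x-y|^2}{2d}+f_2(y)\Bigr)\Bigr).
\]

\begin{lemma}\label{l-pos}
Let $(u_\beta)$ and $(v_\beta)$ be orthonormal families of non-negative
functions in $L^2(U)$. Then for all $k\geq1$,
\[
F_k(-i\mu)\geq(1-C/\mu)^{2k}\sum_\beta\langle T_\mu u_\beta,v_\beta\rangle^{2k}.
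\]
\end{lemma}

\begin{proof}
Here we use the surface measure $dS$. The kernel of $(-\Delta+\mu^2)^{-1}$ in
$\rz^{n+1}$ is a positive decreasing function $E_\mu$ of the distance, with
\begin{equation}\label{free}
E_\mu(\ell)=\frac1{2\mu}\Bigl(\frac\mu{2\pi\ell}\Bigr)^{n/2}e^{-\mu\ell}
\bigl(1+O(1/\mu)\bigr),\qquad \ell\geq d .
\end{equation}
It defines the single layer operators $S_j$ on $L^2(\partial\Omega_j)$ and a
smoothing operator $T:L^2(\partial\Omega_1)\to L^2(\partial\Omega_2)$. The $S_j$
are positive, injective and elliptic of order $-1$, and $H_jv$ is the single
layer potential of $S_j^{-1}v$. Hence $M=T^*S_2^{-1}TS_1^{-1}$. In terms of
Schatten norms,
\[
\tr M^k=\|S_2^{-1/2}TS_1^{-1/2}\|_{2k}^{2k}\geq
\bigl(\|S_1\|\,\|S_2\|\bigr)^{-k}\,\|T\|_{2k}^{2k}.
\]

To bound $\|S_j\|$, write $\partial\Omega_j$ near a point $X$ as a graph over
its tangent plane. In the graph coordinate $y$ we have $|X-X'|\geq|y|$ and
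$dS\leq(1+C|y|^2)dy$. Also
\[
\int_{\rz^n}E_\mu(|y|)\,dy=\frac1{2\mu},\qquad
\int_{\rz^n}|y|^2E_\mu(|y|)\,dy=O(\mu^{-3}),
\]
and the rest of $\partial\Omega_j$ contributes an exponentially small amount.
Schur's test gives $\|S_j\|\leq(1+C/\mu)/(2\mu)$.

Identify $L^2(U)$ isometrically with a subspace of $L^2(\partial\Omega_j)$. This
multiplies the kernel of $T$ by a factor at least $1$, because $dS\geq dx$. By
\eqref{free}, \eqref{excess} and $(d/\ell)^{n/2}\geq e^{-n(\ell-d)/2d}$, the
kernel of $2\mu e^{\mu d}T$ on $U\times U$ is at least $(1-C/\mu)T_\mu(y,x)$.
It remains to use the inequality
$\|T\|_{2k}^{2k}\geq\sum|\langle Tu_\beta,v_\beta\rangle|^{2k}$, valid for all
orthonormal families.
\end{proof}

\begin{proposition}\label{p-imag}
\begin{enumerate}
\item For every $\delta>0$ there is $c>0$ such that, for all large $\mu$ and all
$k\geq1$,
\[
F_k(-i\mu)\geq c\,\mu^{n/2}\,V(1/\mu')\,e^{-2dk(\gamma+\delta)} .
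\]
\item Suppose that $g(x)=O(|x-z|^p)$. If $k$ is large and
$k^{p+2}\leq\mu^{p-2}$, then
\[
F_k(-i\mu)\geq c\,(\mu/k)^{n/2}(\mu k)^{-n/p}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Choose $z\in Z$ with $\gamma(z)=\gamma$. By Lemma \ref{l-quad}(2) there are
non-negative unit vectors $u,v\in L^2(\rz^n)$, supported in a ball $|x|<R$, with
\[
(2\pi d)^{-n/2}\iint e^{-q_z(x,y)/d}u(x)v(y)\,dx\,dy\geq e^{-d(\gamma+\delta/2)}.
\]
For small $\eta>0$, let $\Omega'$ be the image of $\{g\leq1/\mu'\}$ under the
dilation of ratio $\eta$ about $z$. It has volume $\eta^nV(1/\mu')$. On it we
have $|x-z|\leq C\eta$ and, by convexity, $g\leq\eta/\mu'$. Take a maximal
$2R/\sqrt{\mu'}$-separated set of points $x_\beta\in\Omega'$. It has at least
$c\mu^{n/2}V(1/\mu')$ elements. Since $|\nabla f_j|^2\leq Cf_j$, Taylor's
formula gives
\[
\mu'f_j\bigl(x_\beta+x/\sqrt{\mu'}\bigr)\leq\tfrac12f_j''(z)x\cdot x
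+C_R\bigl(\sqrt\eta+\mu^{-1/2}\bigr),\qquad|x|\leq R .
\]
Put $u_\beta(x)=\mu'^{\,n/4}u(\sqrt{\mu'}(x-x_\beta))$, and define $v_\beta$ in
the same way. If $\eta$ is small and $\mu$ is large, then
$(1-C/\mu)\langle T_\mu u_\beta,v_\beta\rangle\geq e^{-d(\gamma+\delta)}$. Now
apply Lemma \ref{l-pos}.

(2) Put $\varrho=(k/\mu)^{1/2}$ and $R=(\mu k)^{-1/p}$. By assumption
$\varrho\leq R$ and $k\leq\mu$. The ball $|x-z|\leq R$ contains at least
$c(R/\varrho)^n$ disjoint balls of radius $\varrho$, and $\mu'g\leq C/k$ on it.
On each small ball take a normalized rescaled copy $u_\beta=v_\beta$ of a fixed
non-negative smooth bump function. Without the factors $e^{-\mu'f_j}$, the
operator $T_\mu$ is the heat operator at time $d/(2\mu')$. Hence
\[
\langle T_\mu u_\beta,u_\beta\rangle\geq
e^{-C/k}\Bigl(1-\frac d{2\mu'}\|\nabla u_\beta\|^2\Bigr)\geq1-C'/k ,
\]
and Lemma \ref{l-pos} gives $F_k(-i\mu)\geq c(R/\varrho)^n$.
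\end{proof}

\section{From the imaginary axis to the poles.}\label{s-poles}

\subsection{A local trace inequality}
In this section $x$ denotes a real frequency.

\begin{proposition}\label{p-trace}
Let $A>0$ and $0<\eps<1/2$. Uniformly for large $x$, $2\leq k\leq x^{1-2\eps}$
and $0\leq\tau\leq A$,
\[
|F_k(x-i)|\leq C\sum_{\substack{x/3\leq\Re\lambda_j\leq3x\\ \Im\lambda_j\leq\tau}}
\frac{e^{-2dk\Im\lambda_j}}{1+(\Re\lambda_j-x)^2}
+x^{2n+5}e^{-2dk\tau}+O(x^{-\infty}).
\]
\end{proposition}

\begin{proof}
Let $A'$ be arbitrarily large. By \eqref{Fbound}, for large $x$ and all
$m\geq1$,
\begin{equation}\label{Fm}
|F_m(\lambda)|\leq Cx^{n+1}e^{dm/k},\qquad
x/3\leq\Re\lambda\leq3x,\quad|\Im\lambda|\leq A'\ln x .
\end{equation}
In the part of this rectangle where $\Im\lambda\leq-1/k$, Proposition
\ref{p-log} shows that $\cM$ has spectral radius less than $1$. There
\begin{equation}\label{logD}
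\ln D(\lambda)=-\sum_{m\geq1}\frac1m\,e^{-2idm\lambda}F_m(\lambda),
\end{equation}
and the $m$th term is $O(x^{n+1}e^{-dm/k})$.

Take $\psi\in C_0^\infty((-d,d))$ with $\psi=1$ on $[-d/2,d/2]$, and put
\[
\phi(w)=\frac1{2\pi}\int e^{iwt}\psi(t)\,dt,\qquad
|\phi(w)|\leq C_L(1+|w|)^{-L}e^{d|\Im w|}.
\]
Let $\lambda_0=x-i$. Let $\Gamma$ be a segment of the line $\Im\lambda=-1/k$,
oriented to the right, whose ends have real parts within $1$ of $x/2$ and $2x$.
We evaluate in two ways the integral
\[
{\mathcal I}=\int_\Gamma\phi(\lambda-\lambda_0)\,e^{2idk\lambda}\ln D(\lambda)\,d\lambda .
\]

First insert \eqref{logD}. In the terms with $m<k$ we move $\Gamma$ up to
$\Im\lambda=A'\ln x$. In those with $m>k$ we move it down to
$\Im\lambda=-A'\ln x$. The vertical sides contribute $O(x^{-\infty})$ in total,
because of the decay of $\phi$. On the new horizontal side
$|e^{2id(k-m)\lambda}|=x^{-2d|k-m|A'}$, while $\phi$ has grown only by a factor
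$x^{dA'}$. By \eqref{Fm}, all these terms together are $O(x^{n+2-dA'})$.

For $m=k$ write $\phi=\phi_++\phi_-$, where
\[
\phi_\pm(w)=-\frac1{2\pi iw}\int_{\pm t>0}e^{iwt}\psi'(t)\,dt .
\]
These functions decay rapidly in $\Re w$, and they decay like $e^{-d|\Im w|/2}$
as $\pm\Im w\to\infty$. Move $\Gamma$ up for $\phi_+$ and down for $\phi_-$. Only
the second deformation crosses $\lambda_0$, where $\phi_-$ has the residue
$-1/(2\pi i)$. So the integral of $\phi(\lambda-\lambda_0)F_k(\lambda)$ equals
$F_k(\lambda_0)+O(x^{n+1-dA'/2})$. Since $A'$ is arbitrary,
\begin{equation}\label{first}
{\mathcal I}=-k^{-1}F_k(\lambda_0)+O(x^{-\infty}).
\end{equation}

For the second evaluation we use the primitive
\[
\Theta(\lambda)=\frac1{2\pi}\int
\frac{e^{i(\lambda-\lambda_0)t+2idk\lambda}}{i(t+2dk)}\,\psi(t)\,dt
\]
of $\phi(\lambda-\lambda_0)e^{2idk\lambda}$. For $|\Im\lambda|\leq A+1$ it
satisfies
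\[
|\Theta(\lambda)|\leq C_L\,k^{-1}(1+|\Re\lambda-x|)^{-L}e^{-2dk\Im\lambda}.
\]
Integration by parts gives
${\mathcal I}=-\int_\Gamma\Theta\,D'/D\,d\lambda+O(x^{-\infty})$.

By \eqref{Fbound}, $\ln|D|\leq Cx^{n+1}$ in any fixed strip, and by
\eqref{logD}, $|\ln D|\leq Cx^{n+1}$ on $\Im\lambda=-1$. Jensen's formula and the
Borel--Carath\'eodory inequality then show that $D$ has $O(x^{n+1})$ zeros in
each unit disc of the strip, and that
\[
\frac{D'(\lambda)}{D(\lambda)}=\sum_{|\lambda_j-\lambda|\leq1}
\frac1{\lambda-\lambda_j}+O(x^{n+1}).
\]
So we can complete $\Gamma$ to a rectangle whose top lies at a height in
$[\tau,\tau+1]$, and whose other three sides stay at distance at least
$x^{-n-3}$ from the zeros. On these sides $D'/D=O(x^{2n+4})$. The vertical sides
contribute $O(x^{-\infty})$. The top, and the residues at the zeros with
$\Im\lambda_j>\tau$, contribute $O(k^{-1}x^{2n+4}e^{-2dk\tau})$. The remaining
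residues give the sum in the statement, divided by $k$. Compare with
\eqref{first}.
\end{proof}

\subsection{Subharmonicity}
\begin{proposition}\label{p-key}
Let $A,C_0>0$ and $0<\delta<1/4$. Let $r$ be large, $\mu=r^{1-\delta}$,
$2\leq k\leq r^{1-3\delta}$ and $0\leq\tau\leq A$. If
$F_k(-i\mu)\geq r^{-C_0}$, then
\begin{equation}\label{key}
c\,\mu\,F_k(-i\mu)\leq
\sum_{\substack{r^{1-2\delta}/3\leq\Re\lambda_j\leq3r\\ \Im\lambda_j\leq\tau}}
e^{-2dk\Im\lambda_j}+r^{2n+6}e^{-2dk\tau},
\end{equation}
with $c>0$ independent of $r$, $k$ and $\tau$.
\end{proposition}

\begin{proof}
By Proposition \ref{p-facts}(a), $|F_k(\lambda)|\leq(C|\lambda|^{N_0})^{2k}$ for
$\Im\lambda\leq-1$. The factor $e^{2idk\lambda}$ in \eqref{Fk} has been exactly
compensated, and $F_k$ has polynomial growth in this half plane. Therefore
\begin{equation}\label{poisson}
\ln F_k(-i\mu)\leq\int_\rz\ln|F_k(x-i)|\,{\mathcal P}(x)\,dx,\qquad
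{\mathcal P}(x)=\frac1\pi\,\frac{\mu-1}{x^2+(\mu-1)^2}.
\end{equation}
We have $|F_k(-x-i)|=|F_k(x-i)|$. Let $\eps=\delta/2$. Using \eqref{Fbound} for
large $|x|$, and the bound above for the other $x$, we get
\[
\ln|F_k(x-i)|\leq(n+1)\ln(1+|x|)+Ck(1+|x|)^{-1+\eps},\qquad x\in\rz .
\]
Let $E=\{r^{1-2\delta}\leq|x|\leq r\}$ and
$\omega=\int_E{\mathcal P}=1-O(r^{-\delta})$. The complement of $E$ contributes
to \eqref{poisson} at most $Cr^{-\delta}\ln r+Ck\mu^{-1+\eps}=o(1)$. By concavity
of the logarithm,
\[
\ln F_k(-i\mu)\leq o(1)+\omega\ln\Bigl(\omega^{-1}\int_E|F_k(x-i)|\,
{\mathcal P}(x)\,dx\Bigr).
\]
Since $F_k(-i\mu)\geq r^{-C_0}$, we have
$F_k(-i\mu)^{1/\omega}\geq(1-o(1))F_k(-i\mu)$. As ${\mathcal P}\leq1/\mu$, it
follows that
\[
\int_{r^{1-2\delta}}^r|F_k(x-i)|\,dx\geq\frac\mu4\,F_k(-i\mu).
\]
On this interval $k\leq x^{1-2\eps}$, so we may integrate the inequality of
Proposition \ref{p-trace}. The term $O(r^{-\infty})$ is absorbed by the left hand
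side of \eqref{key}.
\end{proof}

\subsection{Proof of Theorem \ref{th-main}(2)}
Put $C_1=(2n+7)/(d\eps)$ and let $0<\delta<\min(\eps/2,1/4)$. We apply
Proposition \ref{p-key} with $\tau=\gamma+\eps$ and $k=\lceil C_1\ln r\rceil$.
Its hypothesis holds by Proposition \ref{p-imag}(1), because
$\mu^{n/2}V(1/\mu')\geq c$. The last term in \eqref{key} is at most
$r^{-1}e^{-2dk(\gamma+\delta)}$, which is negligible compared with the left hand
side. By the first part of the theorem, all poles in the sum have
$\Im\lambda_j\geq\gamma-\delta$ when $r$ is large. Their number is therefore at
least
\[
c\,\mu^{1+n/2}\,V(1/\mu')\,e^{-4dk\delta}\geq
c\,r^{1+\frac n2-(1+\frac n2+4dC_1)\delta}\,V(1/r).
\]
These poles have $\Re\lambda_j\leq3r$. Replace $r$ by $r/3$, use
$V(3/r)\geq V(1/r)$, and let $\delta\to0$.\qed

\subsection{Proof of Theorem \ref{th-flat}}
Take $\tau=(3r)^{-\alpha}$ and $k=\lceil r^{\alpha+\delta}\rceil$. Since
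$\alpha(p+2)<p-2$, for small $\delta$ and large $r$ we have
$k\leq r^{1-3\delta}$ and $k^{p+2}\leq\mu^{p-2}$. So Propositions
\ref{p-imag}(2) and \ref{p-key} apply. The last term in \eqref{key} is
$O(r^{-\infty})$. Each term of the sum is at most $1$ and comes from a pole with
$\Im\lambda_j\leq(\Re\lambda_j)^{-\alpha}$. The number of these poles with
$\Re\lambda_j\leq3r$ is thus at least
\[
c\,\mu\,(\mu/k)^{n/2}(\mu k)^{-n/p}\geq
r^{1+\frac n2(1-\alpha)-\frac np(1+\alpha)-C\delta}.
\]
Again replace $r$ by $r/3$ and let $\delta\to0$.\qed

\appendix
\section{Basic properties of the quantum billiard operator.}\label{s-app}

For strictly convex obstacles the statements of Proposition \ref{p-facts} are
well known; see \cite{Ge} and \cite[\S6]{NSZ}. We explain why they hold without
strict convexity.

\subsection{One convex obstacle}
We use the theorem of Melrose and Sj\"ostrand \cite{MS},
\cite[Theorem 24.5.3]{Ho}: away from the singularities of the data, the
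singularities of a solution of the wave equation with Dirichlet data propagate
along generalized rays. Outside one convex obstacle there are no strictly
gliding points, and at glancing points of higher order the gliding vector field
is the free one. So a generalized ray is straight except at transversal
reflections. A ray that leaves the obstacle transversally never returns, so
there is at most one reflection. In particular $\Omega_j$ is non-trapping.

Let $R_j$ be the Dirichlet resolvent outside $\Omega_j$. By Vainberg's argument
\cite[\S4.6]{DZ}, $\psi R_j\psi$ is holomorphic in every $\Lambda_A$ and is
$O(|\lambda|^{-1}e^{C|\sigma|})$ there, with $C$ in the exponent independent of
$A$. Moreover, up to an error $O(|\lambda|^{-\infty})$, it is the
Fourier--Laplace transform of the wave propagator cut off to a fixed time
interval. For $\sigma\leq-1$ we simply have $\|R_j\|\leq1$. By extension of
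boundary data and elliptic regularity, $H_j$ satisfies corresponding polynomial
bounds between Sobolev spaces.

\subsection{Proof of Proposition \ref{p-facts}}
(a) Let $X\in\partial\Omega_j$, and let $X'$ lie on the other obstacle. The
kernel of $\cM$ is the normal derivative in $X$ of the Green function
\[
R_j(X',\cdot)=E(X',\cdot)-H_j\bigl(E(X',\cdot)|_{\partial\Omega_j}\bigr),
\]
where $E$ is the free outgoing kernel. Since $|X-X'|\geq d$, each derivative of
$E$ is $O(|\lambda|^Ce^{d\sigma})$ for $\sigma\leq-1$, and
$O(|\lambda|^Ce^{C|\sigma|})$ in $\Lambda_A$. Finitely many derivatives of the
kernel control the trace norm.

(b) Write $Hv=H_1v_1+H_2v_2$. Its boundary value is $(I+\cM)v$. If $R_0$ is the
free resolvent, then
\begin{equation}\label{res}
Rw=R_0w-H(I+\cM)^{-1}\bigl(R_0w|_{\partial\cO}\bigr).
\end{equation}
This gives the resolvent bound. Fix $\lambda_*\in\Lambda_A$. By the theory of
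Gohberg and Sigal \cite[Appendix C]{DZ}, the order of the zero of $D$ at
$\lambda_*$ is the dimension of the space of polar parts of the functions
$v=(I+\cM)^{-1}w$, with $w$ holomorphic. Likewise, the multiplicity of the pole
is the dimension of the space of polar parts of the functions $Rw$, with $w$
holomorphic and compactly supported \cite[\S4.2]{DZ}. The map $v\mapsto Hv$
sends the first space into the second, because $Hv$ is outgoing and has
holomorphic boundary values. It is onto by \eqref{res}. It is injective, because
Green's formula over $\partial\Omega_j$ recovers $H_jv_j$, and hence $v_j$, from
$Hv$.

(c) Solve the wave equation outside $\Omega_j$ forward in time with given
Dirichlet data, and restrict the solution to the other obstacle. Let
${\mathcal K}(t)$ be the kernel of this map. Follow a singularity of the
solution backward along its generalized ray. The solution vanishes for
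$t\ll0$, so the ray must meet a singularity of the data. By the description of
the rays above, it does so before, or at, a transversal reflection. Thus the
singularities of ${\mathcal K}$ lie over the straight segments that define
$\cR$, and ${\mathcal K}$ is smooth for large $t$. In $\Lambda_A$ the
corresponding block of $\cM$ equals
$\int e^{-i\lambda t}\vartheta(t){\mathcal K}(t)\,dt+O(h^\infty)$ for a fixed
cutoff $\vartheta$. The factor $e^{\sigma t}$ costs only a power of $h$, and (c)
follows.

(d) Near $K$ the rays are transversal to both obstacles, and geometrical optics
applies. On data microlocalized there, $v\mapsto\partial_\bn H_jv$ is a classical
pseudodifferential operator with principal symbol $-i\lambda\,\Xi\cdot\bn$.
Insert this in Green's formula
\[
H_jv(X')=\int_{\partial\Omega_j}
\bigl(v\,\partial_\bn E-E\,\partial_\bn H_jv\bigr)\,dS ,
\]
and use the complete expansion of $E$, whose leading term is \eqref{free} with
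$\mu=i\lambda$. Stationary phase gives the stated form of the kernel, with
\[
a_0=e^{i\pi n/4}\,\chi(\rho')\chi(\rho)\,\ell^{-n/2}\,
\bigl(\Xi(\rho)\cdot\bn\bigr)\sqrt{1+|\nabla f_j|^2}.
\]
Since $|\nabla f_j|^2\leq C(\ell-d)$, the bound on $a_0$ follows.\qed

\end{document}
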